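\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Lap}{\mathsf{Lap}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\tOm}{\tilde{\Omega}}
\newcommand{\tTh}{\tilde{\Theta}}
\newcommand{\cA}{\mathcal{A}}

\title{The Space Cost of Differential Privacy in Data Streams:\\ Tight Unconditional Bounds for Queries and Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many streaming algorithms can be made differentially private with little extra space. The known exceptions either rely on cryptographic assumptions or concern user-level privacy, where one person contributes many stream items.

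We prove unconditional exponential separations between private and non-private space when each person contributes a single item. They hold for the basic task of answering $m$ counting queries about $n$ records from a universe of size $N$. Without privacy, $O(\log m\log N)$ bits give constant accuracy. We show that the optimal private space is (1) $\tTh(\min\{\sqrt m,(N/n)^{1/3}\})$ when $m\ll n^2$, and (2) $\tTh((N/n)^{1/3}+N/n^3)$ when $m\gg n^2$. The lower bounds are information-theoretic, and the matching upper bounds come from a new low-space alternative to private multiplicative weights. The same bounds hold for $1$-means clustering of moving points. We also show that private $1$-median in insertion-only graph streams needs linear space for every approximation factor, while logarithmic space gives a constant factor without privacy.
\end{abstract}

\section{Introduction}

A streaming algorithm reads its input once and keeps only a small summary of it~\cite{AMS}. When the input describes people, we would also like its outputs to satisfy differential privacy (DP)~\cite{DMNS}. These two goals are often compatible. For example, Epasto, Mukherjee and Zhong~\cite{EMZ} showed that Euclidean $k$-means and $k$-median clusterings can be released privately at every timestep in space polylogarithmic in the stream length.

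It is much less clear when the goals conflict. The paper~\cite{EMZ} closes by asking for an information-theoretic space lower bound for any DP streaming problem. It notes that the one bound then known, due to Dinur, Stemmer, Woodruff and Zhou~\cite{DSWZ}, needs cryptographic assumptions and says nothing about clustering. Epasto, Lyu and Manurangsi~\cite{ELM} recently gave an unconditional separation under \emph{user-level} privacy. Their hardness comes from having to remember which users contribute very many updates, so it does not apply when each person contributes one item. To our knowledge, no unconditional separation for approximating a function was known under this weaker, standard notion of privacy.

In this work we prove such a separation for answering counting queries, and we determine the private space complexity of that task up to polylogarithmic factors. We then derive space lower bounds for private clustering.

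\subsection{Differential Privacy Model and Query Problem}

The stream consists of $n$ records $D=(x_1,\dots,x_n)\in[N]^n$ followed by $m$ queries $q_1,\dots,q_m:[N]\to[-1,1]$. Each query is given as its table of values, so the stream has $T=n+mN$ symbols. A \emph{counting query} has values in $\{-1,1\}$. After receiving $q_j$, the algorithm releases an estimate $a_j\in[-1,1]$ of
\[
q_j(D)=\frac1n\sum_{i=1}^n q_j(x_i).
\]
The algorithm is \emph{$\alpha$-accurate} if $\E\max_j|a_j-q_j(D)|\le\alpha$ for every fixed stream. Two streams are \emph{neighboring} if they differ in a single record.

\begin{definition}[Differential privacy~\cite{DMNS}]
An algorithm is $(\eps,\delta)$-DP if its output sequences $a,a'$ on any two neighboring streams satisfy $\Pr[a\in\mathcal O]\le e^{\eps}\Pr[a'\in\mathcal O]+\delta$ for every event $\mathcal O$.
\end{definition}

The \emph{space} of an algorithm is the number of bits it retains from one record or query to the next. The current query can be read freely. Our sharpest statements distinguish memory spent on the records from memory spent on the queries.

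\begin{definition}[$(s_0,s_1)$-algorithm]\label{def:alg}
An $(s_0,s_1)$-algorithm with random tape $R$ computes a \emph{summary} $M_0=f_0(R,D)\in\{0,1\}^{s_0}$. On query $j$ it computes $(a_j,M_j)=f_j(R,M_0,\dots,M_{j-1},q_j)$, where the \emph{state} $M_j$ lies in $\{0,1\}^{s_1}$. The functions $f_j$ are arbitrary.
\end{definition}

An algorithm with space $s$ is an $(s,s)$-algorithm. The definition does not charge for time, for randomness, or for rereading old states. Our lower bound allows all of this. Our algorithm uses fresh random bits and keeps only its summary and latest state.

\subsection{Our Results}

The notations $\tO,\tOm,\tTh$ hide factors polynomial in $\log(nmN/\delta)$, $1/\alpha$ and $1/\eps$. Without privacy, a random sample of $O(\alpha^{-2}\log(2m))$ records is $\alpha$-accurate. Our main result gives the cost with privacy.

\begin{theorem}[Main]\label{thm:main}
Let $0<\alpha\le1/4$, $0<\eps\le1$ and $0<\delta\le1/(100n)$. There are an absolute constant $C$ and a threshold $K_0=\tO(1)$ such that the following holds whenever $K_0\le n\le N$. Let $S$ be the least space of an $\alpha$-accurate $(\eps,\delta)$-DP algorithm.
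\begin{enumerate}
\item (Few queries) If $m\le (n/K_0)^2$, then $S=\tTh\big(\min\{\sqrt m,\ (N/n)^{1/3}\}\big)$.
\item (Many queries) If $m\ge Cn^2\ln n$, then $S=\tTh\big((N/n)^{1/3}+N/n^3\big)$.
\end{enumerate}
The lower bounds hold already for counting queries.
\end{theorem}

The two cases cover every $m$ outside a polylogarithmic window around $n^2$. Both follow from one tradeoff. An algorithm that keeps $K$ records' worth of information, and answers many more than $K^2$ queries, needs about $N/(nK^2)$ bits of state. That many bits also suffice.

\begin{theorem}[Lower bound]\label{thm:lower}
There are absolute constants $c,C>0$ with the following property. Let $2\le n\le N$, let $s_0,s_1\ge1$, and put $K=\min\{s_0,n\}$. Suppose an $(s_0,s_1)$-algorithm is $(1,\frac1{100n})$-DP and satisfies $\E|a_j-q_j(D)|\le1/4$ for every $j$ and every stream of counting queries. If $m\ge CK^2\ln n$, then
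\[
s_1\ \ge\ \frac{cN}{nK^2\ln n}.
\]
\end{theorem}

\begin{theorem}[Upper bound]\label{thm:upper}
Let $\alpha,\eps\in(0,1]$, $\delta\in(0,1/2]$ and $n\le N$. There is $K_0=\tO(1)$ such that for every integer $K$ with $K_0\le K\le n$ there is a streaming algorithm with these guarantees.
\begin{enumerate}
\item (Privacy) It is $(\eps,\delta)$-DP.
\item (Accuracy) It is $\alpha$-accurate.
\item (Space) It builds its summary in one pass using $\tO(K)$ bits, and its state has $\tO(1+N/(nK^2))$ bits.
\end{enumerate}
\end{theorem}

In terms of the stream length, the separation is nearly as large as possible. An exponential separation also remains when the entries of the queries are treated as private events.

\begin{corollary}\label{cor:sep}
Take $\alpha=1/4$, $\eps=1$, $\delta=n^{-2}$, and counting queries.
\begin{enumerate}
\item For suitable $n,m$ polylogarithmic in $N$, the non-private space is $O(\log T\log\log T)$ and the private space is $\tTh(T)$.
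\item Suppose that every symbol of the stream is protected, and that record $i$ is chosen from the $i$-th of $n$ disjoint blocks of $[N]$. For suitable $n,m,N$, the non-private space is $O(\log^2T)$ and the private space is $\tTh(T^{1/6})$.
\end{enumerate}
\end{corollary}

In the first case, a private algorithm needs exponentially more memory than it takes to store the whole dataset.

\begin{remark}
Two features of the setting are necessary. First, $\delta$ cannot be much larger than $1/n$, since answering from a sample of $O(\log m)$ records is $(0,O(\log m)/n)$-DP. Second, the queries must have long descriptions. Otherwise private multiplicative weights~\cite{HR} can be run in small space by storing the few queries on which it updates.
\end{remark}

We next turn to clustering. For a stream of fixed Euclidean points, \cite{EMZ} already achieves a constant factor in small space, so we let the geometry arrive in the stream. In the \emph{moving points} problem, $N$ objects have public positions $q_j(x)\in[-1,1]$ in epoch $j$. The private records say which $n$ objects are to be clustered. In each of $m$ epochs the algorithm releases a center $a_j$, with $1$-means cost $\sum_i(q_j(x_i)-a_j)^2$.

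\begin{corollary}\label{cor:moving}
Suppose that, with probability $0.95$, the cost in every epoch must be at most $1.01\cdot\OPT_j+0.01n$. Then $O(\log(2m)\log N)$ bits suffice without privacy, and the optimal private space obeys the bounds of Theorem~\ref{thm:main}.
\end{corollary}

Our last result needs only insertions and a single output. In \emph{graph $1$-median}, the stream lists the weighted edges of a public graph on $[N]$ and then $n$ private client vertices. Distances are shortest-path distances truncated at $1$. The algorithm outputs one vertex, whose cost is the sum of its distances to the clients. This is the problem of~\cite{GLMRT} for $k=1$, with the metric given in the stream.

\begin{theorem}\label{thm:graph}
Let $\kappa\ge1$ be arbitrary and let $N/n$ exceed an absolute constant. A one-pass $(1,\frac1{400n})$-DP algorithm for graph $1$-median that achieves cost at most $\kappa\cdot\OPT+n/2$ with probability $2/3$ uses $\Omega(\frac Nn\log\frac Nn)$ bits, even on forests.
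\end{theorem}

For a suitable $n=\Theta(\log N)$, the exponential mechanism~\cite{MT} meets this guarantee with $\kappa=1$, and the lower bound is linear in the number of stream items. Without privacy, a random client costs at most $4\cdot\OPT$ with probability $2/3$ and takes $O(\log N)$ bits to store. Theorem~\ref{thm:graph} is much easier than Theorem~\ref{thm:main}, because it exploits a non-private algorithm's freedom to output a record. In Theorem~\ref{thm:main} both algorithms approximate the same numbers, which is the kind of separation sought in~\cite{DSWZ}.

\subsection{Related Work}

Independent noise answers about $n^2$ queries. Exponentially many can be answered by mechanisms that learn from earlier queries~\cite{RR,HR}. In particular, private multiplicative weights maintains a histogram over all $N$ elements. Dwork, Naor and Vadhan~\cite{DNV} showed that \emph{stateless} mechanisms cannot go much beyond $n^2$ queries. Theorems~\ref{thm:lower} and~\ref{thm:upper} with $K=n$ determine how much state is needed: $\tTh(1+N/n^3)$ bits, given free access to the dataset. Ullman~\cite{Ullman}, building on~\cite{DNRRV}, proved that polynomial-time mechanisms face the same $n^2$ barrier if one-way functions exist. Our result is an unconditional counterpart for space.

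The closest earlier work is~\cite{DSWZ}. There the records are secret keys, and the task is to average $m$ encrypted attributes. Assuming subexponentially secure encryption, efficient private algorithms need $\tOm(\sqrt m)$ space. We obtain this bound for ordinary counting queries, with no assumption and no limit on running time. Kaplan, Mansour, Nissim and Stemmer~\cite{KMNS} used bounded-storage cryptography to separate adaptive from oblivious streaming unconditionally. Their result concerns adaptively chosen inputs, whereas our hard streams are fixed in advance.

\paragraph{Recent Works.} The lower bound of~\cite{ELM} is $T^{1/3-o(1)}$, for user-level private distinct counting under a promise on the users' activity, and it also uses fingerprinting. Ours needs neither repeated users nor a promise. Cohen et al.~\cite{Retro} prove error lower bounds for weakly stateful mechanisms that satisfy a prefix-forgetting condition. On the algorithmic side, \cite{Consistent} improves the clustering guarantees of~\cite{EMZ}, and~\cite{GTZ} gives a black-box framework for private continual release in small space.

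\subsection{Our Techniques}

\paragraph{The cryptographic argument does not carry over.}
Fingerprinting~\cite{Tardos,BUV,DSSUV} shows that accurate answers to $m$ random queries have total correlation $\Omega(m)$ with the records. Privacy allows only $\tO(\sqrt m)$ per record. If an algorithm could correlate only with the $K$ records it has stored, we would get $K=\tOm(\sqrt m)$. Encryption enforces this in~\cite{DSWZ}. Without encryption it is false, since the algorithm can read every table entry and can learn from the queries where the data lies. Theorem~\ref{thm:upper} does exactly that. A lower bound therefore has to limit the speed of this learning.

\paragraph{Our Approach.}
We plant a sparse random set $W\subseteq[N]$. Each query has one random bias on $W$ and another off $W$. The records come from a random half of $W$, and the other half consists of \emph{decoys}. Accuracy forces the entries in $W$ to have constant total influence on each answer. We bound this influence by two comparisons.

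The first compares decoys with background elements. The dataset does not distinguish them, so only the states $M_1,\dots,M_m$ can. When $ms_1\ll N/n$, the decoys are effectively hidden and have negligible influence. This step is an information direct-sum argument in the style of~\cite{BJKS,Shamir,SWXZ}.

The second compares records with decoys. The queries do not distinguish them, so only the summary $M_0$ can. It identifies $O(K)$ records with confidence, and we show that all the others behave like decoys. Thus $O(K)$ records carry the whole correlation $\Omega(m)$, which contradicts privacy when $m\gg K^2$.

\paragraph{Boosting low-space learners.}
A sample of $K$ records supports about $H\approx K^2$ noisy answers. So we want to predict all but about $H$ answers from the earlier ones. The experts algorithm of Peng and Rubinstein~\cite{PR} has small average regret over $H$ rounds and $N/n$ experts using about $N/(nH)$ bits. However, it predicts with a single element, and it requires losses that do not depend on its own choices. The usual rule of updating on mistakes violates this requirement.

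We instead arrange $O(\log m)$ learners in a chain, as in online boosting~\cite{BKL} and boosting for queries~\cite{DRV}. Each learner's losses depend only on the learners before it. We cap and subsample the boosting weights so that each learner sees $O(H)$ rounds. Privacy is charged only for the rounds in which a noisy answer is revealed, using the target-charging idea of Cohen and Lyu~\cite{CL}.

\section{Space Lower Bound Framework}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower} from three lemmas, whose proofs are in Appendix~\ref{app:missing}. Theorem~\ref{thm:main} and its corollaries follow in Section~\ref{sec:mainproofs}. Theorems~\ref{thm:upper} and~\ref{thm:graph} are proved in Appendices~\ref{app:upper} and~\ref{app:graph}.

Fix an algorithm as in Theorem~\ref{thm:lower} and put $\delta=1/(100n)$. By discarding later answers, we may assume $m=\lceil CK^2\ln n\rceil$. Let $B=\lfloor N/n\rfloor$. If $B<8$, the theorem is trivial for small $c$, so assume $B\ge8$. Set
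\[
\rho=2/B\le1/4,\qquad \gamma=\rho\, m s_1 .
\]
It suffices to show that $\gamma$ is at least an absolute constant.

\paragraph{Hard distribution.} We use only the first $nB$ elements, divided into $n$ blocks of size $B$. All queries equal $1$ on the remaining elements, which we ignore.
\begin{enumerate}
\item Each element $x$ independently gets a type $t_x$, equal to $0$, $1$ or $2$ with probabilities $1-2\rho$, $\rho$ and $\rho$. Let $W=\{x:t_x\ge1\}$. Elements of type $1$ are the decoys.
\item Record $i$ is the first element of type $2$ in block $i$. If there is none, it is the first element of the block.
\item For each $j$, draw $p_j,b_j$ independently and uniformly from $[-\frac12,\frac12]$. Let $\mu_{j,x}=p_j$ for $x\in W$, and $\mu_{j,x}=b_j$ otherwise.
\item Draw all entries $q_j(x)\in\{-1,1\}$ independently, with means $\mu_{j,x}$.
\end{enumerate}
Changing one type between $0$ and $1$ leaves the dataset unchanged. Changing one type between $1$ and $2$ changes at most one record and leaves the law of the queries unchanged. We write $\omega=(R,(p_j,b_j)_{j\le m})$, and $t_{-x}$ for all types other than $t_x$.

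\paragraph{Influences.} Given $R$ and $M_0,\dots,M_{j-1}$, let $F_j(\mu)$ be the expected $j$-th answer on a table with independent $\pm1$ entries and mean vector $\mu$. This is a multilinear function with values in $[-1,1]$. The \emph{influence} of $x$ in round $j$ is
\[
\phi_{j,x}=\frac{\partial F_j}{\partial\mu_x}(\mu_j)\in[-1,1].
\]
By multilinearity, this derivative does not involve $\mu_{j,x}$. Hence $\phi_{j,x}$ is a function of
\[
V_x=(\omega,\ t_{-x},\ M_0,\dots,M_m),
\]
and it is the same function for every value of $t_x$. Moreover,
\begin{equation}\label{eq:infl}
\E\Big[a_j\,\frac{q_j(x)-\mu_{j,x}}{1-\mu_{j,x}^2}\ \Big|\ \omega,t,q_1,\dots,q_{j-1}\Big]=\phi_{j,x},
\qquad\text{and}\qquad \sum_x\phi_{j,x}^2\le\frac43 .
\end{equation}
The identity follows by conditioning on $q_j(x)$. The inequality is Bessel's inequality for the orthonormal variables $(q_j(x)-\mu_{j,x})/(1-\mu_{j,x}^2)^{1/2}$, together with $1-\mu_{j,x}^2\ge3/4$.

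\paragraph{Analysis.} The first lemma says that accuracy forces $W$ to be influential.

\begin{lemma}[Accuracy]\label{lem:acc}
For every $j$, we have $\E\sum_{x\in W}\phi_{j,x}\ge\frac13$ and $\E\sum_{x\notin W}\phi_{j,x}\le2$.
\end{lemma}

The second says that an algorithm with a small state cannot find the decoys.

\begin{lemma}[Hiding]\label{lem:hide}
For every $j$, each of the following is at most $51\gamma$:
\[
\text{(a) }\ \E\!\sum_{x:t_x=1}\!\phi_{j,x},\qquad
\text{(b) }\ \E\!\sum_{x:t_x=1}\!\min\{1,m\phi_{j,x}^2\},\qquad
\text{(c) }\ \E\,\#\Big\{x:t_x=1,\ \sum_{i=1}^m\phi_{i,x}^2>1\Big\}.
\]
\end{lemma}

The third concerns the fingerprinting scores
\[
\psi_x=\sum_{j=1}^m a_j\,\frac{q_j(x)-\mu_{j,x}}{1-\mu_{j,x}^2}.
\]
Each summand lies in $[-2,2]$. Let $\tau=\sqrt m+\sqrt{8m\ln(1000n)}$.

\begin{lemma}[Privacy]\label{lem:priv}
$\E\,\#\{x\in W:\psi_x>\tau\}\le204\gamma+0.028$.
\end{lemma}

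\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For $x\in W$, let $\sigma_x=1$ if $t_x=2$ and $\sigma_x=-1$ if $t_x=1$. Define
\[
\theta_x=\E[\sigma_x\mid\omega,W,M_0],\qquad I=\{x\in W:\theta_x>1/2\}.
\]
Given $(\omega,W)$, the signs $\sigma_x$ are independent and uniform. Lemma~\ref{lem:info} in Appendix~\ref{app:prelim} and $\E|W|=4n$ therefore give
\begin{equation}\label{eq:theta}
\E\sum_{x\in W}\theta_x^2\le\min\{2s_0,4n\}\le4K,\qquad\text{and so}\qquad \E|I|\le16K .
\end{equation}
Given $(\omega,W)$, the queries are independent of the pair $(\sigma,M_0)$. Thus $\theta_x$ is also the conditional mean of $\sigma_x$ given $(\omega,W,M_0,q_1,\dots,q_m)$. For any bounded functions $Y_x$ of these variables, it follows that
\begin{equation}\label{eq:swap}
\E\sum_{x\in W}(1-\theta_x)Y_x=\E\sum_{x\in W}(1-\sigma_x)Y_x=2\,\E\sum_{x:t_x=1}Y_x .
\end{equation}
The influences are such functions. By Lemma~\ref{lem:acc},
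\[
\frac m3\ \le\ \sum_j\E\sum_{x\in W}(1-\theta_x)\phi_{j,x}
\ +\ \sum_j\E\sum_{x\in W\setminus I}\theta_x\phi_{j,x}
\ +\ \sum_j\E\sum_{x\in I}\theta_x\phi_{j,x}.
\]
We bound the three terms in order. The first is at most $102\gamma m$, by \eqref{eq:swap} and Lemma~\ref{lem:hide}(a).

For the second, all $\theta,\phi\in[-1,1]$ satisfy $|\theta\phi|\le\theta^2/m+\min\{1,m\phi^2\}$. This is trivial when the minimum equals $1$, and follows from the AM--GM inequality otherwise. On $W\setminus I$ we also have $1\le2(1-\theta_x)$. By \eqref{eq:theta}, \eqref{eq:swap} and Lemma~\ref{lem:hide}(b), the second term is at most
\[
4K+2\sum_j\E\sum_{x\in W}(1-\theta_x)\min\{1,m\phi_{j,x}^2\}\ \le\ 4K+204\gamma m .
\]

For the third, note that $I$ and the $\theta_x$ are determined by $(\omega,t)$. By \eqref{eq:infl}, the third term equals $\E\sum_{x\in I}\theta_x\psi_x$. We have $0<\theta_x\le1$ on $I$, and $\psi_x\le2m$ always. By \eqref{eq:theta} and Lemma~\ref{lem:priv}, this term is at most $16K\tau+2m(204\gamma+0.028)$.

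Adding the bounds, dividing by $m$, and using $\tau\ge1$, we obtain
\[
\frac13\le714\gamma+0.056+\frac{20K\tau}{m}.
\]
Since $\tau=O(\sqrt{m\ln n})$ and $m\ge CK^2\ln n$, the last term is at most $0.1$ when $C$ is large enough. Hence $\gamma\ge1/5000$. Finally $s_1=\gamma B/(2m)$ and $B\ge N/(2n)$, which proves the theorem.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main}, Corollary~\ref{cor:sep} and Corollary~\ref{cor:moving}}\label{sec:mainproofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bounds, apply Theorem~\ref{thm:lower} with $s_0=s_1=S$ and $K=\min\{S,n\}$. Either $m<CK^2\ln n$, or $SK^2\ge cN/(n\ln n)$. The first alternative gives $S=\tOm(\sqrt m)$, and it is impossible when $m\ge Cn^2\ln n$. The second gives both $S=\tOm((N/n)^{1/3})$ and $S=\tOm(N/n^3)$.

For the upper bounds, Theorem~\ref{thm:upper} with $K=\min\{n,\max\{K_0,\lceil(N/n)^{1/3}\rceil\}\}$ gives space $\tO((N/n)^{1/3}+N/n^3)$ for every $m$. This proves the second case. It also proves the first case when $(N/n)^{1/3}\le\sqrt m$, because then $N\le n^4$ and so $N/n^3\le(N/n)^{1/3}$.

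It remains to achieve space $\tO(\sqrt m)$ when $n\ge K_0\sqrt m$. Sample $K=\tO(\sqrt m)$ records without replacement. Answer each query by its sample mean plus Laplace noise of scale $\tO(\sqrt m)/K$, clipped to $[-1,1]$. This is private by advanced composition~\cite{DRV} and accurate by standard tail bounds. After enlarging $K_0$ if necessary, we have $K\le n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sep}]
For the first item, take $n=\lceil\log^aN\rceil$ for a large constant $a$, and $m=\lceil Cn^2\ln n\rceil$. Then $n\ge K_0$ and $T=\tTh(N)$, and the second case of Theorem~\ref{thm:main} applies.

For the second item, take $N=n^4$ and $n=\tTh(\sqrt m)$ with $n\ge K_0\sqrt m$. Then $T=\tTh(m^3)$. The proof of Theorem~\ref{thm:lower} uses accuracy and privacy only on streams whose $i$-th record lies in block $i$, so the lower bound $\tOm(\sqrt m)$ still holds. On these streams the records are distinct. Changing one table entry therefore changes one sample mean by at most $2/K$. So the $\tO(\sqrt m)$-space algorithm above protects every symbol.
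\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moving}]
We may clip centers to $[-1,1]$. The cost in epoch $j$ equals $\OPT_j+n(a_j-q_j(D))^2$, and $\OPT_j\le n$. A successful clustering algorithm thus has $\E\max_j|a_j-q_j(D)|\le\sqrt{0.02}+2\cdot0.05<1/4$. Conversely, by Markov's inequality, a $\frac1{200}$-accurate algorithm has $\max_j|a_j-q_j(D)|\le0.1$ with probability at least $0.95$.
\end{proof}

\section{Conclusion and Future Work}

Protecting a single record can increase the space needed for a basic streaming task exponentially, without any computational assumption. For counting queries, the optimal tradeoff is $K$ stored records against about $N/(nK^2)$ bits of state.

Our algorithm is accurate for query sequences fixed in advance, and the optimal space for adaptively chosen queries remains open. So does the optimal space under pure DP, where our lower bound applies but our algorithm does not. It would also be interesting to know whether a similar separation holds for a function that has a small linear sketch.

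\appendix

\section{Preliminaries}\label{app:prelim}

\paragraph{Information theory.} Divergences are in nats. For distributions $P_0,P_1$ with positive likelihood ratio $\Lambda=dP_1/dP_0$, we use the standard comparison of the Hellinger, Kullback--Leibler and $\chi^2$ divergences:
\begin{equation}\label{eq:div}
\E_{P_0}(\sqrt\Lambda-1)^2\ \le\ \KL(P_0\|P_1)\ \le\ \E_{P_0}\frac{(\Lambda-1)^2}{\Lambda}.
\end{equation}

\begin{lemma}\label{lem:info}
Let $Y_1,\dots,Y_r$ be independent $\pm1$ variables, and let $M$ take at most $2^s$ values. Then $\sum_i\E\big(\E[Y_i\mid M]-\E Y_i\big)^2\le2s$.
\end{lemma}
\begin{proof}
By Pinsker's inequality, the $i$-th term is at most $2I(Y_i;M)$. By independence, $\sum_iI(Y_i;M)\le I(Y_1,\dots,Y_r;M)\le s\ln2$.
\end{proof}

\paragraph{Learning with experts.} In each of $\mathsf T$ rounds, a learner chooses one of $\mathsf E$ experts and then sees a loss in $[0,1]$ for every expert. Its regret is its total loss minus that of the best single expert. Rescaling to losses in $[-1,1]$ doubles the regret.

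\begin{theorem}[Theorem 1.1 in~\cite{PR}]\label{thm:PR}
Let $\mathsf E,\mathsf T$ be sufficiently large and let $\mathrm{polylog}(\mathsf{ET})\le \mathsf S\le\mathsf E$. There is a learner using space $\mathsf S$ that, on every loss sequence fixed in advance, has regret at most $\sqrt{\mathsf{ET}/\mathsf S}\cdot\mathrm{polylog}(\mathsf{ET})$ with probability at least $1-(\mathsf{ET})^{-\omega(1)}$.
\end{theorem}

\paragraph{Differential Privacy background.} We use post-processing, basic adaptive composition, and the Laplace mechanism. We also use the following form of target charging~\cite{CL}, which we prove for completeness.

\begin{lemma}\label{lem:charge}
Let $0<\eps\le1$, $0<\delta\le1/2$, let $H^*\ge4\ln(1/\delta)$ be an integer, and put $\eps_0=\eps/(21\sqrt{H^*\ln(1/\delta)})$. Consider a mechanism with finitely many rounds, each of whose outcomes is $(\eps_0,0)$-DP given the earlier outcomes. If it stops after $H^*$ outcomes different from $\bot$, then its sequence of outcomes is $(\eps,\delta)$-DP.
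\end{lemma}
\begin{proof}
Fix neighboring inputs and a history, and let $P,P'$ be the two laws of the next outcome. Let $Z=\ln(dP/dP')$, so that $|Z|\le\eps_0\le1/2$. Let $h$ indicate an outcome other than $\bot$, and let $\pi,\pi'$ be its means under $P,P'$. All expectations are under $P$.

We claim $|Z(\bot)|\le4\eps_0\pi$. This is clear if $\pi\ge1/4$. Otherwise $|\pi-\pi'|\le2\eps_0\pi$ and $\pi,\pi'\le1/2$, which again gives the claim. Hence $\E Z^2\le17\eps_0^2\pi$. Also $1=\E e^{-Z}\le1-\E Z+\E Z^2$, so $\E Z\le\E Z^2$.

Put $\lambda=2\ln(1/\delta)/\eps\ge1$ and $\nu=\ln(1/\delta)/H^*\le1/4$. Then $51\lambda^2\eps_0^2\le\nu/2$ and $|\lambda Z-\nu h|\le1$. Using $e^z\le1+z+z^2$ for $|z|\le1$,
\[
\E e^{\lambda Z-\nu h}\le1+3\lambda^2\E Z^2-\nu\pi+2\nu^2\pi\le1 .
\]
Apply this bound round by round. Since $\sum h\le H^*$, we get $\E e^{\lambda\sum Z}\le e^{\nu H^*}=1/\delta$. Thus $\Pr[\sum Z>\eps]\le e^{-\lambda\eps}/\delta=\delta$, which implies $(\eps,\delta)$-DP.
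\end{proof}

\section{Low-Space DP Query Algorithm}\label{app:upper}

For $G\subseteq[N]$, let $D(G)$ be the fraction of records in $G$. We first show how to choose about $N/n$ experts privately, so that they meet any fixed set containing many records. Frequent elements are found by combining the sampler of~\cite{AMS} with reporting probabilities in the style of~\cite{CGSS}. The other elements are found by hashing.

\begin{lemma}[Private pool]\label{lem:pool}
Let $\lambda,\beta,\eps',\delta'\in(0,1/2]$ and $r=\lceil(8/\lambda)\ln(1/\beta)\rceil$, and suppose $r/\eps'\le n\le N$. There is a one-pass $(\eps',\delta')$-DP algorithm using $O(r\log N)$ bits that outputs the description of a list of $O\big(\frac{r^2\ln(r/\delta')}{\eps'\lambda}\cdot\frac Nn\big)$ elements of $[N]$. For each fixed $G$ with $D(G)\ge\lambda$, the list meets $G$ with probability at least $1-\beta$.
\end{lemma}
\begin{proof}
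Put $\eps_1=\eps'/r$, $\delta_1=\delta'/r$, $g(i)=\min\{1,\delta_1e^{\eps_1(i-1)}\}$ and $f_0=2\lceil1+\ln(1/\delta_1)/\eps_1\rceil$. Choose a prime $P\in[N,2N]$, regard $[N]$ as a subset of $\mathbb Z_P$, and let $k=\min\{P,\lceil4f_0P/(\lambda n)\rceil\}$. Repeat the following two steps independently $r$ times.
\begin{enumerate}
\item Choose a uniformly random position in $D$. Let $x$ be the record there, and let $i$ count the occurrences of $x$ from that position onward. Add $x$ to the list with probability $g(i)/2$.
\item Choose uniform $a,b\in\mathbb Z_P$. Add $a,a+b,\dots,a+(k-1)b$ to the list, replacing entries outside $[N]$ by $1$. Only $a$ and $b$ are stored.
\end{enumerate}
The size and space bounds are immediate.

For privacy, step 1 adds an element of multiplicity $f$ with probability $\Gamma(f)/(2n)$, where $\Gamma(f)=\sum_{i=1}^fg(i)$. We have $\Gamma(f+1)\le\delta_1+e^{\eps_1}\Gamma(f)$, and replacing a record raises only one multiplicity. The probability of adding nothing is at least $1/2$ and rises by at most $1/(2n)$. So it grows by a factor of at most $1+1/n\le e^{\eps_1}$. Hence step 1 is $(\eps_1,\delta_1)$-DP. Step 2 ignores the data, and composition gives the claim.

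Now fix $G$, and call an element frequent if its multiplicity is at least $f_0$. Since $g(i)=1$ for $i\ge f_0/2$, we have $\Gamma(f)\ge f/2$ for $f\ge f_0$. If the frequent elements of $G$ have mass at least $\lambda/2$, then step 1 hits $G$ with probability at least $\lambda/8$.

Otherwise $|G|\ge\lambda n/(2f_0)$, and step 2 hits $G$ with probability at least $1/2$. Indeed, if $k=P$, it covers $\mathbb Z_P$ whenever $b\neq0$. If $k<P$, the terms are pairwise independent and the expected number in $G$ is at least $2$, so Chebyshev's inequality applies. In either case, all $r$ repetitions miss $G$ with probability at most $(1-\lambda/8)^r\le\beta$.
\end{proof}

\paragraph{Parameters.} Set $\eta=\alpha/20$, $L=\lceil\eta^{-2}\ln(2m)\rceil$ and $\beta=\eta/L$. For an integer $H$, put $H^*=5LH$ and $\eps_0=\eps/(42\sqrt{H^*\ln(2/\delta)})$. Let $H$ be the largest integer for which
\begin{equation}\label{eq:K}
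K\ \ge\ \frac8{\eta^2}\ln\frac{4m}\eta+\frac4{\eta\eps_0}\ln\frac{2m}\eta .
\end{equation}
For a large enough $K_0=\tO(1)$ we have $H=\tTh(K^2)$, and $H$ exceeds each of the finitely many $\tO(1)$ thresholds needed below. In particular, $H\ge4/(\eta^2\beta)$ and $H^*\ge4\ln(2/\delta)$.

We use $L$ independent learners $\cA_0,\dots,\cA_{L-1}$ from Theorem~\ref{thm:PR}. Each has its own pool of experts from Lemma~\ref{lem:pool}, with $\lambda=\eta/5$, failure probability $\beta$, $\eps'=\eps/(2L)$ and $\delta'=\delta/(2L)$. The condition on $n$ holds because $n\ge K_0$.

Pad each pool with repetitions to a fixed length $\mathsf E$ with $H\le\mathsf E=\tO(H+N/n)$. Give each learner horizon $2H$ and space $\lceil\chi\mathsf E/H\rceil$, where $\chi=\tO(1)$ is large enough and $H\ge\chi$. By Theorem~\ref{thm:PR}, on any fixed sequence of at most $2H$ losses in $[-1,1]$, the regret is at most $\eta H$ with probability at least $1-\beta$. (Shorter sequences can be padded with zero losses.) A learner changes its chosen element only when it is fed a loss, and it ignores all losses after the first $2H$.

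\begin{framed}
\noindent\textbf{Algorithm 1: \textsf{DP-Boosted-Experts}}

\smallskip
\noindent\textbf{Initialize.} In one pass over $D$, build the $L$ pools and store the records $Y$ at $K$ random distinct positions.

\smallskip
\noindent\textbf{Update}$(q_j)$.
\begin{enumerate}
\item Let $\hat v_j$ be $q_j(Y)+\Lap(2/(K\eps_0))$, clipped to $[-1,1]$.
\item For $0\le\ell<L$, let $u_{\ell,j}$ be the value of $q_j$ on the element currently chosen by $\cA_\ell$.
\item For $0\le\ell\le L$, compute
\[
r_{\ell,j}=\eta\sum_{i<\ell}(u_{i,j}-\hat v_j),\qquad w_{\ell,j}=\frac{H\cosh r_{\ell,j}}{m(1+8\eta^2)^\ell}.
\]
Round $j$ is \emph{alive at level $\ell$} if $w_{0,j},\dots,w_{\ell,j}\le1$.
\item For each $\ell<L$, draw $U_{\ell,j}$ uniformly from $[0,1]$. If the round is alive at level $\ell$ and $U_{\ell,j}<w_{\ell,j}|\tanh r_{\ell,j}|$, feed $\cA_\ell$ the loss $x\mapsto\sgn(r_{\ell,j})\,q_j(x)$.
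\item The round is \emph{silent} if it is alive at level $L$ and no learner was fed. In that case output $\frac1L\sum_{\ell<L}u_{\ell,j}$. Otherwise output $\hat v_j$.
\item After $H^*$ non-silent rounds, stop and answer all later queries with $0$.
\end{enumerate}
\end{framed}

\subsection{Proof of Theorem~\ref{thm:upper}}

\begin{lemma}[Privacy of Theorem~\ref{thm:upper}]
Algorithm 1 is $(\eps,\delta)$-DP.
\end{lemma}
\begin{proof}
The pools together are $(\eps/2,\delta/2)$-DP. Fix them. Also fix the sampled positions, the learners' coins and the $U_{\ell,j}$, none of which depend on the data.

Define the outcome of round $j$ to be $\bot$ if the round is silent, and $\hat v_j$ otherwise. No learner changes in a silent round. In any other round, all updates can be computed from $\hat v_j$. So the learners' states and the released answers are functions of the outcomes. Given the earlier outcomes, the current one is a function of $\hat v_j$, which is $(\eps_0,0)$-DP because $q_j(Y)$ has sensitivity $2/K$. By Lemma~\ref{lem:charge}, the outcomes are $(\eps/2,\delta/2)$-DP. Composing with the pools completes the proof.
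\end{proof}

\begin{lemma}[Accuracy of Theorem~\ref{thm:upper}]
Algorithm 1 is $\alpha$-accurate.
\end{lemma}
\begin{proof}
We analyze the algorithm without its stopping rule, and check at the end that the rule is not triggered. Write $v_j=q_j(D)$. By \eqref{eq:K}, Hoeffding's inequality and the Laplace tail bound, with probability at least $1-\eta$ we have $|\hat v_j-v_j|\le\eta$ for all $j$. Fix a sample and noise values for which this holds.

Let $J_\ell$ be the set of rounds alive at level $\ell$, and let $J_{-1}=[m]$. We show that, with probability at least $1-4L\beta$,
\begin{equation}\label{eq:pot}
\sum_{j\in J_{\ell-1}}w_{\ell,j}\le H\qquad\text{for all }0\le\ell\le L,
\end{equation}
and every learner is fed at most $2H$ times. For $\ell=0$, \eqref{eq:pot} holds with equality.

\emph{Inductive step.} The randomness of level $\ell$ consists of its pool, the coins of $\cA_\ell$, and the variables $U_{\ell,j}$. The numbers $r_{\ell,j},w_{\ell,j}$ and the set $J_\ell$ depend only on the randomness of lower levels. Fix that randomness, and assume \eqref{eq:pot} for some $\ell<L$.

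For $j\in J_\ell$, put $\pi_j=w_{\ell,j}|\tanh r_{\ell,j}|\le1$ and $\zeta_j=\sgn(r_{\ell,j})$. Let $F$ be the set of rounds fed to $\cA_\ell$. It contains each $j\in J_\ell$ independently with probability $\pi_j$, and it is independent of the learner's pool and coins. Since $\sum_j\pi_j\le H$, Chebyshev's inequality gives $|F|\le2H$ except with probability $1/H\le\beta$.

Fix such an $F$. Let $\mathcal L(x)=\sum_{j\in F}\zeta_jq_j(x)\in[-2H,2H]$. Its mean over the records is $\bar{\mathcal L}=\sum_{j\in F}\zeta_jv_j$. Markov's inequality for $\mathcal L+2H$ shows that the set $G=\{x:\mathcal L(x)\le\bar{\mathcal L}+\eta H\}$ has $D(G)\ge\eta/5$. So the pool meets $G$ except with probability $\beta$. Given $F$ and the pool, the loss sequence is fixed, so the regret is at most $\eta H$ except with probability $\beta$. When both events hold,
\begin{equation}\label{eq:fed}
\sum_{j\in F}\zeta_j(u_{\ell,j}-v_j)\le2\eta H .
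\end{equation}

We now remove the conditioning on $F$ and consider
\[
\sum_{j\in J_\ell}\big(\pi_j-\mathbf 1[j\in F]\big)\,\zeta_j(u_{\ell,j}-v_j).
\]
The value $u_{\ell,j}$ is determined before $U_{\ell,j}$ is drawn. So this is a sum of martingale differences, with variance at most $4H$. It exceeds $\eta H$ with probability at most $4/(\eta^2H)\le\beta$. Adding it to \eqref{eq:fed}, we get that except with probability $4\beta$ in total,
\begin{equation}\label{eq:edge}
\sum_{j\in J_\ell}w_{\ell,j}\tanh(r_{\ell,j})\,(u_{\ell,j}-v_j)\le3\eta H .
\end{equation}
Replacing $v_j$ by $\hat v_j$ raises the left side of \eqref{eq:edge} by at most $\eta H$.

For $|z|\le1$ we have $\cosh(r+z)\le(1+z^2+z\tanh r)\cosh r$. Apply this with $z=\eta(u_{\ell,j}-\hat v_j)$, for which $z^2\le4\eta^2$. We obtain
\[
\sum_{j\in J_\ell}w_{\ell+1,j}\le\frac{(1+4\eta^2)H+\eta\cdot4\eta H}{1+8\eta^2}=H ,
\]
which completes the induction.

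\emph{Conclusion.} Each round in $J_{\ell-1}\setminus J_\ell$ has $w_{\ell,j}>1$, so by \eqref{eq:pot} there are at most $H$ of them. The number of non-silent rounds is therefore at most $(L+1)H+2LH<H^*$, and the algorithm does not stop early.

A non-silent round has error at most $\eta$. In a silent round $w_{L,j}\le1$, so $\cosh r_{L,j}\le me^{8\eta^2L}$ and $|r_{L,j}|\le\ln(2m)+8\eta^2L\le9\eta^2L$. The output differs from $\hat v_j$ by $|r_{L,j}|/(\eta L)\le9\eta$. Thus all errors are at most $10\eta$, except with probability $\eta+4L\beta=5\eta$. Errors never exceed $2$, so the expected maximum error is at most $20\eta=\alpha$.
\end{proof}

\begin{lemma}[Space of Theorem~\ref{thm:upper}]
The summary takes $\tO(K)$ bits and the state takes $\tO(1+N/(nK^2))$ bits.
\end{lemma}
\begin{proof}
The summary holds $K$ records and $L$ pool descriptions of $\tO(1)$ bits each, all built in one pass. The state holds the counters and the $L$ learners. Each learner uses $\tO(\mathsf E/H)=\tO(1+N/(nH))$ bits, and $H=\tTh(K^2)$.
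\end{proof}

\section{One-Shot Clustering in Graph Streams}\label{app:graph}

The proof again compares records with decoys, but only one memory state is involved.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Let $G=\lfloor N/(40n)\rfloor$ and $\delta=1/(400n)$. Independently give each vertex $x$ a uniform label $g(x)\in[G]$, and mark it with probability $1/2$. For each label, join its vertices in increasing order by a path with edges of length $1/(4\kappa N)$. The edge stream depends only on $g$.

For $h\in[G]$, let $W_h=g^{-1}(h)$ and let $Z_h$ be its marked part. If $|Z_h|<n$, pad it to size $n$ with copies of vertex $1$. Let $D_h$ be a uniformly random ordered selection of $n$ of the resulting items, without replacement. Choose $h$ uniformly, use $D_h$ as the clients, and let $y$ be the output.

\emph{Accuracy.} The size $|Z_h|$ is binomial with mean $N/(2G)\in[20n,40n]$. By Chebyshev's inequality, it is below $n$ with probability less than $0.06$. Otherwise $\OPT\le n/(4\kappa)$, so the permitted cost is at most $3n/4$, while every vertex outside $W_h$ costs $n$. Hence $\Pr[y\in W_h]\ge0.6$.

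\emph{Privacy.} Fix $g$, $h$, a vertex $x\in W_h$, and all marks except that of $x$. The client lists with $x$ marked and with $x$ unmarked can be coupled to differ in at most one position. To do so, draw the list with $x$ marked. If $x$ was selected, replace it by a random unused marked vertex of $W_h$, or by a padding item if there is none. Applying privacy and averaging gives
\[
\Pr[y=x,\ x\in Z_h]\le e\cdot\Pr[y=x,\ x\in W_h\setminus Z_h]+\frac{\delta}{2G}.
\]
Summing over $x$, the additive terms total at most $40n\delta=0.1$. Therefore $\Pr[y\in W_h\setminus Z_h]\ge0.5/(1+e)\ge1/8$.

\emph{Space.} Fix the algorithm's coins, the marks, the labels of marked vertices, and all lists $D_1,\dots,D_G$. The labels of the unmarked vertices remain independent and uniform. For each of the $2^s$ possible memory states $M$ after the edges, let $y_h(M)$ be the output on clients $D_h$. Let $X_M$ count the $h$ for which $y_h(M)$ is unmarked and has label $h$.

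For fixed $M$, the variable $X_M$ is the sum, over unmarked $x$, of the indicators of $g(x)\in\{h:y_h(M)=x\}$. These indicators are independent and have total mean at most $1$, so $\E\,G^{X_M}\le e^{G}$. By Jensen's inequality,
\[
\ln G\cdot\E\max_MX_M\le\ln\sum_M\E\,G^{X_M}\le s\ln2+G .
\]
After averaging over what we fixed, the previous step gives $\E\max_MX_M\ge G/8$. Hence $s\ln2\ge G(\frac18\ln G-1)$, as required.
\end{proof}

\section{Missing Proofs from Section~\ref{sec:lower}}\label{app:missing}

\begin{proof}[Proof of Lemma~\ref{lem:acc}]
The bias $p_j$ is independent of $(R,t,M_0,\dots,M_{j-1},b_j)$. With these fixed, the derivative of $F_j(\mu_j)$ with respect to $p_j$ is $\sum_{x\in W}\phi_{j,x}$. Since $p_j$ is uniform on $[-\frac12,\frac12]$, integration gives
\[
\E\sum_{x\in W}\phi_{j,x}=\E[a_j\mid p_j=\tfrac12]-\E[a_j\mid p_j=-\tfrac12],
\]
where conditioning means running the experiment with that value of $p_j$.

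Each record lies in $W$ with the same probability $f\ge1-(1-\rho)^B\ge1-e^{-2}$. As $\E b_j=0$, we have $\E[q_j(D)\mid p_j=p]=fp$. Accuracy holds for every fixed stream, so the difference above is at least $f-\frac12\ge\frac13$.

The same calculation with $b_j$ in place of $p_j$ expresses $\E\sum_{x\notin W}\phi_{j,x}$ as a difference of two expectations of $a_j$. That difference is at most $2$.
\end{proof}

To prove Lemma~\ref{lem:hide}, we first show that bounds for background elements transfer to decoys.

\begin{lemma}\label{lem:transfer}
For each $x$, let $Y_x\in[-1,1]$ be a function of $V_x$. Then
\[
\E\sum_{x:t_x=1}Y_x\ \le\ \frac{\rho}{1-2\rho}\ \E\sum_{x:t_x=0}(Y_x+Y_x^2)\ +\ 44\gamma .
\]
\end{lemma}
\begin{proof}
For $i\in\{0,1\}$, let $P^x_i$ be the law of $V_x$ given $t_x=i$. We first show that
\begin{equation}\label{eq:kl}
\sum_x\KL(P^x_0\|P^x_1)\le22\,ms_1 .
\end{equation}
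The dataset is the same for $t_x=0$ and $t_x=1$, so $(\omega,t_{-x},M_0)$ has the same law in both cases. We apply the chain rule to $M_1,\dots,M_m$. Define
\[
\xi_{j,x}=\E[\,q_j(x)-\mu_{j,x}\mid\omega,t,M_0,\dots,M_j\,].
\]
Given $(\omega,t,M_0,\dots,M_{j-1})$, the entries of $q_j$ are independent with means $\mu_{j,x}$. So Lemma~\ref{lem:info} gives $\sum_x\E\,\xi_{j,x}^2\le2s_1$. Since $\Pr[t_x=0]\ge1/2$, we get $\sum_x\E[\xi_{j,x}^2\mid t_x=0]\le4s_1$.

Now fix $(\omega,t_{-x},M_0,\dots,M_{j-1})$. The two laws of $q_j$ differ only in the mean of entry $x$. Their likelihood ratio is
\[
\frac{1+p_jq_j(x)}{1+b_jq_j(x)}=1+\frac{p_j-b_j}{1-b_j^2}\,\big(q_j(x)-b_j\big)\ \in\ [\tfrac13,3].
\]
The likelihood ratio of $M_j$ is the conditional expectation of this ratio given $M_j$, under $t_x=0$. It is therefore at least $1/3$, and it differs from $1$ by at most $\frac43|\xi_{j,x}|$. By \eqref{eq:div}, round $j$ contributes at most $\frac{16}3\E[\xi_{j,x}^2\mid t_x=0]$ to $\KL(P_0^x\|P_1^x)$. Summing over $j$ and $x$ gives at most $\frac{64}3ms_1$, which proves \eqref{eq:kl}.

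Write $dP_1^x/dP_0^x=(1+g_x)^2$ with $g_x>-1$. Pointwise,
\[
(1+g_x)^2Y_x=Y_x+2g_xY_x+g_x^2Y_x\le Y_x+Y_x^2+2g_x^2 .
\]
Taking expectations under $P_0^x$ and using \eqref{eq:div},
\[
\E[Y_x\mid t_x=1]\le\E[Y_x+Y_x^2\mid t_x=0]+2\,\KL(P_0^x\|P_1^x).
\]
Multiply by $\rho$, sum over $x$, and apply \eqref{eq:kl}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hide}]
We apply Lemma~\ref{lem:transfer} three times, using $\rho/(1-2\rho)\le2\rho$ and $\rho\le\rho m\le\gamma$.

For (a), take $Y_x=\phi_{j,x}$. Lemma~\ref{lem:acc} and \eqref{eq:infl} give the bound $2\rho(2+\frac43)+44\gamma\le51\gamma$.

For (b), take $Y_x=\min\{1,m\phi_{j,x}^2\}$. For (c), let $Y_x$ indicate that $\sum_i\phi_{i,x}^2>1$. In both cases $Y_x^2\le Y_x$, and \eqref{eq:infl} gives $\sum_xY_x\le\frac43m$. The bound is then $\frac{16}3\rho m+44\gamma\le51\gamma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:priv}]
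We start with the decoys. By \eqref{eq:infl}, given $(\omega,t)$, the quantity $\psi_x-\sum_j\phi_{j,x}$ is a sum of $m$ martingale differences, each confined to an interval of length $4$. By the Azuma--Hoeffding inequality, it exceeds $\sqrt{8m\ln(1000n)}$ with probability at most $1/(1000n)$.

If $\sum_j\phi_{j,x}^2\le1$, then $\sum_j\phi_{j,x}\le\sqrt m$. There are $2n$ decoys in expectation, so Lemma~\ref{lem:hide}(c) gives
\[
\E\,\#\{x:t_x=1,\ \psi_x>\tau\}\le51\gamma+0.002 .
\]

For elements of type $2$, fix $x$. The biases, the types $t_{-x}$ and the queries have the same joint law given $t_x=1$ as given $t_x=2$. Fix all of them, leaving only $R$ random. The two streams are then equal or neighboring, and $\psi_x$ is the same function of the answers in both. Applying privacy and averaging,
\[
\Pr[\psi_x>\tau\mid t_x=2]\le e\cdot\Pr[\psi_x>\tau\mid t_x=1]+\delta .
\]
Multiply by $\rho$, sum over the $nB$ elements, and add the decoys. We obtain
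\[
\E\,\#\{x\in W:\psi_x>\tau\}\le(1+e)(51\gamma+0.002)+2n\delta\le204\gamma+0.028 .\qedhere
\]
\end{proof}

\end{document}
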